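\documentclass[reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{convention}[subsection]{Convention}

\newcommand{\defn}{\textbf}
\newcommand{\noproof}{\hfill\qed}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Grp}{\mathsf{Grp}}
\newcommand{\tR}{\widetilde R}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\Map}{Map}
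\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Generalised homology via group laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which homology theories arise from a variety of groups in the way that singular homology arises from abelian groups. Combining geometric small cancellation with an obstruction argument, we prove that a connective ring spectrum \(R\) with \(\pi_0R=\Z\) does so if and only if its homotopy groups are countable and \(\pi_1R=0\). The variety can be chosen so that its connected simplicial groups are equivalent to connected \(R\)-modules. On finite perfect groups, the comonadic homology of its reflector, given by the higher Hopf formulae, is then the \(R\)-homology of the classifying space. Thus connective complex \(K\)-theory and complex bordism come from group laws, while connective real \(K\)-theory and stable homotopy do not.
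\end{abstract}

\maketitle

\section{Introduction}

The theorem of Dold and Thom~\cite{Dold-Thom}, in its simplicial form, identifies the homotopy groups of the free abelian group on a pointed simplicial set \(K\) with the reduced homology of \(K\). Milnor~\cite{Milnor} showed that the free group on \(K\) is a model for \(\Omega\Sigma K\). Every other variety of groups \(\V\) gives a construction of the same kind, the free \(\V\)-group \(\Gamma(K)\). Schwede~\cite{Schwede} attached to \(\V\) a ring spectrum which describes \(\Gamma(K)\) in the stable range.

On the algebraic side, the reflector \(F\colon\Grp\to\V\) has comonadic homology groups \(H_n(Y,F)\) in the sense of Barr and Beck~\cite{Barr-Beck}. Everaert, Gran and Van der Linden~\cite{EGVdL} expressed these by higher Hopf formulae, using categorical Galois theory. Afsa and Van der Linden~\cite{AVdL} recently identified them with the higher \v Cech derived functors of Donadze, Inassaridze and Porter~\cite{DIP}. Both results hold for every variety, but neither says which invariants a variety can produce. Abelian groups give integral homology. Nilpotent varieties give the stages of the lower central series tower of Curtis~\cite{Curtis}, and the application to algebraic \(K\)-theory in~\cite{DIP} uses all of these at once. We know of no earlier example of a variety of groups which yields an extraordinary homology theory.

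\emph{Which homology theories come from group laws?} Say that \(\V\) \emph{represents} a connective ring spectrum \(R\) if, naturally in connected \(K\),
\[
\Gamma(K)\simeq\Omega^\infty(R\wedge K).
\]
Our main result, Theorem~\ref{Main}, answers the question when \(\pi_0R=\Z\): such an \(R\) is represented by a variety of groups if and only if its homotopy groups are countable and \(\pi_1R=0\). For the variety we construct, the homotopy theory of connected simplicial \(\V\)-groups is that of connected \(R\)-modules, and
\[
H_n(Y,F)\cong\tR_n(BY)\qquad(n\geq1)
\]
whenever \(F(Y)\) is trivial, in particular for every finite perfect group (Corollary~\ref{Homology}). So the Hopf formulae of a single Birkhoff reflector compute the complex bordism of all finite perfect groups, and those of another compute their connective \(K\)-homology.

The proof has a homotopical half and a geometric half. To kill an unwanted homotopy class of \(\Gamma(K)\), we declare it to be the boundary of a new word. This imposes a law, and so also all its substitution instances, which might destroy the classes we wish to keep. The geometric half (Theorem~\ref{Aspherical}) shows that a sufficiently generic word has no unforeseen consequences: the relatively free groups have aspherical presentations whose relators are indexed by explicit conjugacy classes of tuples. The homotopical half (Lemma~\ref{Key}) deduces that a comparison map to \(\Omega^\infty(R\wedge K)\) survives each new law. The only obstruction comes from tuples which lie in a cyclic subgroup, and it takes values in \(\pi_1R\).

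Several ideas are borrowed. Varieties with torsion-free aspherical free groups were first constructed by Ol'shanskii~\cite[Chapter~9]{Olshanskii}, and our relators are modelled on his; see also Ivanov and Storozhev~\cite{IS}. We iterate small cancellation in the manner of Delzant and Gromov~\cite{DG} and Coulon~\cite{Coulon14,Coulon16}. Lemma~\ref{Quotient} follows arguments found there and in~\cite{Coulon11,CFH}. The words of Section~\ref{section words} are relatives of Ivanov's test words~\cite{Ivanov} and of the uniform small cancellation words of Kharlampovich and Sklinos~\cite{KS}. Trading higher cells for relations goes back to Kan and Thurston~\cite{KT}. To our knowledge, Theorem~\ref{Aspherical}, which treats arbitrary sequences of laws with prescribed boundary values, and the results of Section~\ref{section induction} are new.

\subsection*{Structure of the paper}
Section~\ref{section basic} fixes notation and introduces tame actions on hyperbolic spaces. Section~\ref{section words} constructs a pair of words which encodes five elements in two. Section~\ref{section operations} shows that tameness survives coning off and small cancellation. Section~\ref{section laws} combines these to obtain aspherical laws. Section~\ref{section induction} contains the homotopical induction and the main result.

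\section{Basic concepts}\label{section basic}

For a pointed set \(S\), let \(P(S)\) be the free group on \(S\) with the base point as neutral element. For a variety \(\V\) with reflector \(F\), put \(\Gamma(S)=FP(S)\). As in~\cite{EGVdL,AVdL}, we write \(H_n(Y,F)=\pi_{n-1}F(P_\bullet)\), where \(P_\bullet\to Y\) is the comonadic free resolution. Ring spectra are associative (\(E_1\)), and \(\tR(X)\) is the fibre of \(R\wedge X_+\to R\).

\begin{definition}
A variety \(\V\) \defn{represents} a connective ring spectrum \(R\) if there is a natural transformation \(\Gamma(S)\to\Omega^\infty(R\wedge S)\), between functors from finite pointed sets to spaces, whose prolongation is an equivalence on every connected pointed simplicial set.
\end{definition}

We call a group \defn{sparse} if the centraliser \(E(g)\) of each \(g\neq1\) is infinite cyclic and malnormal. From now on, ``centraliser'' in a sparse group means a subgroup of this form. In such a group roots are unique, commuting conjugates are equal, and a non-commuting pair commutes with no non-trivial element. If \(g\) and \(h\) do not commute, then \([g,h]=ghg^{-1}h^{-1}\) commutes neither with \(g\) nor with \(g[g,h]g^{-1}\). A tuple is \defn{cyclic} if its entries commute pairwise.

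\begin{convention}
We work in \(\delta\)-hyperbolic length spaces. A geodesic is a path whose length exceeds the distance between its ends by at most \(\delta\). The symbol \(O(t)\) denotes a quantity bounded by a constant times \(t\). The constant may depend on words already fixed, but never on a group or a space. Any further dependence is shown as a subscript.

We write \(\|g\|\) for the stable translation length of an isometry. It is \defn{loxodromic} if \(\|g\|>0\), and \defn{elliptic} if its orbits are bounded. The \defn{energy} of a tuple is \(\en(z)=\inf_p\max_i d(z_ip,p)\). We use the following standard facts~\cite[Section~2]{Coulon14}.
\begin{itemize}
\item[(H1)] Projection on a quasi-convex set is \(1\)-Lipschitz up to \(O(\delta)\), and a geodesic from \(p\) to the set passes within \(O(\delta)\) of the projection of \(p\). A bounded number of pairwise intersecting quasi-convex sets are \(O(\delta)\)-close to a common point.
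\item[(H2)] Suppose that a broken geodesic has Gromov products at most \(t\) at its corners, and segments longer than a suitable multiple of \(t+\delta\). Then it is \(O(t+\delta)\)-close to a geodesic, and its length is additive up to \(O(t+\delta)\) per corner.
\item[(H3)] An isometry \(g\) moves the midpoint of \([p,gp]\) by \(\|g\|+O(\delta)\), and its displacement function is convex up to \(O(\delta)\). A group with bounded orbits has an orbit of diameter \(O(\delta)\).
\item[(H4)] A loxodromic \(g\) has an \defn{axis}, the cylinder of~\cite{Coulon14}. It is a strongly quasi-convex set, \(O(\delta)\)-close to a line, which \(g\) translates by \(\|g\|+O(\delta)\). A point at distance \(s\) from the axis is moved by \(\|g\|+2s+O(\delta+\delta^2/\|g\|)\).
\end{itemize}
Two axes \defn{run parallel} where they are \(O(\delta)\)-close. Their \defn{overlap} is the diameter of the projection of one on the other. Up to \(O(\delta)\), it is the length along which they run parallel.
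\end{convention}

\begin{definition}
An action of a sparse group on a \(\delta\)-hyperbolic space, with \(\delta\leq A\), is \defn{\(A\)-tame} if the following conditions hold. Every element is elliptic or loxodromic. Each centraliser \(E\) has an invariant set \(\Lambda_E\), chosen equivariantly, which is its axis if \(E\) is loxodromic and has diameter at most \(A\) otherwise. Finally, writing \(\Lambda_g=\Lambda_{E(g)}\):
\begin{itemize}
\item[(T1)] \(d(gp,p)\geq2d(p,\Lambda_g)-A\) for all \(g\neq1\) and all \(p\);
\item[(T2)] the axes of non-commuting loxodromic elements \(g\), \(h\) have overlap at most \(12\max(\|g\|,\|h\|)+A\).
\end{itemize}
\end{definition}

Rescaling the metric rescales \(A\). By (T1) and (H4), in an \(A\)-tame action
\begin{equation}\label{displacement}
d(gp,p)=\|g\|+2d(p,\Lambda_g)+O(A)\qquad(g\neq1).
\end{equation}
In particular \([p,gp]\) passes within \(O(A)\) of the projection of \(p\) on \(\Lambda_g\).

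\begin{lemma}\label{Energy}
In an \(A\)-tame action:
\begin{enumerate}
\item the points moved at most \(t\) by two non-commuting elements form a set of diameter \(O(t+A)\);
\item the energy of a non-cyclic tuple with at most five entries is, up to \(O(A)\), the largest energy of a non-cyclic pair of its entries;
\item if \(x\) and \(y\) do not commute and \(a=[x^{13},y^{13}]\), then \(a\) does not commute with \(xax^{-1}\), and \(\en(x,y)\leq\|a\|+O(A)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{displacement} and (T2). For (2), let \(t\) be that largest energy. Each non-trivial entry belongs to a non-cyclic pair, and commuting non-trivial entries have the same set \(\Lambda\). So the sets of points moved at most \(t+O(A)\) by the individual entries intersect pairwise, and (H1) applies.

The first claim of (3) holds in any sparse group. For the second, observe that
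\[
\|gh\|\geq2d(\Lambda_g,\Lambda_h)-O(A)\qquad(g,h\neq1).
\]
Indeed, if this distance is large, let \(p\) be the midpoint of a shortest path between the two sets. By \eqref{displacement}, we may apply (H2) to \(p\), \(gp\), \(ghp\), \(ghgp\), \dots

By symmetry assume \(\|x\|\geq\|y\|\), and put \(s=d(\Lambda_x,\Lambda_y)\). Then \(\en(x,y)\leq\|x\|+2s+O(A)\). Since \(a\) is the product of \(x^{13}y^{13}x^{-13}\) and \(y^{-13}\), it suffices to show that
\[
d(x^{13}\Lambda_y,\Lambda_y)\geq\|x\|+2s-O(A).
\]
If \(s\) is a large multiple of \(A\), this follows from \eqref{displacement} for \(x^{13}\) and (H1). Otherwise we may assume \(x\) loxodromic. The projections of \(\Lambda_y\) and \(x^{13}\Lambda_y\) on \(\Lambda_x\) have diameter at most \(12\|x\|+O(A)\), and differ by a translation of length \(13\|x\|\). Hence they are at least \(\|x\|-O(A)\) apart.
\end{proof}

\section{Generic words}\label{section words}

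List the primes from \(5\) onwards as \(p_1,p_2,\dots\). Given an exponent \(n\), the \defn{block} of index \(j\) is
\[
U_j(a,b)=a^n\,b^{3n}\,a^{p_jn}\,b^n.
\]

\begin{definition}
In an \(A\)-tame action, a \defn{\(C\)-word} is an expression
\[
w=t_1U_{j_1}(a,b)\cdots t_lU_{j_l}(a,b)
\]
with distinct indices, where \(a\) and \(b\) are conjugate and do not commute, \(\alpha=\|a\|\) is at least \(A/C\), and \(\en(a,b,t_1,\dots,t_l)\leq C\alpha\).
\end{definition}

We repeat this expression periodically in both directions. The \defn{prefix} of a block is the element \(w^qt_1U_{j_1}\cdots t_i\) which precedes it, and prefixes of syllables are defined likewise. A syllable \(c^{kn}\) with prefix \(Q\) determines the centraliser \(QE(c)Q^{-1}\). Consecutive syllables can determine the same centraliser only at a junction of blocks. The two conjugates of \(a\) concerned are then equal, and we merge the two syllables into one with exponent \(2n\).

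\begin{lemma}\label{Tiles}
Let \(n\) be large in terms of \(C\). A \(C\)-word \(w\) is loxodromic, and its axis is divided periodically into consecutive \defn{tiles}, one for each syllable. A syllable with exponent \(kn\) has a tile of length \(kn\alpha+O_C(\alpha)\). Except for \(O_C(\alpha)\) at either end, this tile runs parallel to the axis of the corresponding centraliser. Moreover \(\|w\|\geq n\alpha\), and \(\|u\|\geq n\alpha/13\) for every \(u\neq1\) commuting with \(w\).
\end{lemma}
\begin{proof}
Take a point \(o\) which nearly realises the energy. By \eqref{displacement} it is \(O_C(\alpha)\)-close to \(\Lambda_a\) and \(\Lambda_b\). Join the points \(Qo\), where \(Q\) runs through the prefixes of the syllables. Each segment has the stated length and follows the corresponding axis. Consecutive centralisers are distinct, so the Gromov products at the corners are \(O_C(\alpha)\) by (T2). Now apply (H2).

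An element \(u\neq1\) commuting with \(w\) has the same axis as \(w\). It fails to centralise one of two consecutive centralisers, so (T2) gives the last inequality.
\end{proof}

\begin{lemma}\label{Matching}
Let \(w\), \(w'\) be \(C\)-words with \(C^{-1}\leq\alpha/\alpha'\leq C\) and a common exponent \(n\), large in terms of \(C\) and the indices.
\begin{enumerate}
\item Suppose that their axes run parallel along the tiles of a block of \(w\) with prefix \(Q\), and along one more tile on each side. Then these are the tiles of a block of \(w'\) of the same index. If \(Q'\) is its prefix, then \(Q'^{-1}Q\) conjugates \((a,b)\) to \((a',b')\).
\item Suppose that \(w\) and \(w'\) commute, and that their sequences of indices are either equal or disjoint. Then they are equal, and a power of \(w\) conjugates \((a,b,t_1,\dots,t_l)\) to \((a',b',t'_1,\dots,t'_l)\).
\end{enumerate}
\end{lemma}
\begin{proof}
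(1) By (T2), a tile of \(w\) and a tile of \(w'\) which share more than \(O_C(\alpha)\) have the same centraliser. All tiles are much longer than this, and consecutive ones have different centralisers. So the four tiles of the block agree with four consecutive tiles of \(w'\) up to \(O_C(\alpha)\).

Ratios of consecutive exponents lie in a fixed finite set. For large \(n\), corresponding ratios are therefore equal. Whichever way we read \(w'\), the ratio \(p_j/3\) occurs only in passing from the second to the third syllable of a block of index \(j\). This identifies the block of \(w'\).

Let \(E_1,\dots,E_4\) be the four common centralisers, and put \(M=Qa^nb^{3n}\). Then \(Mb^{3n}M^{-1}\) is the unique element of \(E_2\) conjugating \(E_1\) to \(E_3\). Similarly, \(Ma^{p_jn}M^{-1}\) is the unique element of \(E_3\) conjugating \(E_2\) to \(E_4\). The same holds for \(w'\). Since roots are unique, \(g=M'^{-1}M\) conjugates \((a,b)\) to \((a',b')\). Substituting this in \(M=M'g\) gives \(Q=Q'g\).

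(2) Part (1) applies to every block. It always gives the same \(g\), because \(a\) and \(b\) do not commute. Comparing the equations \(Q=Q'g\) for consecutive blocks gives \(t'_i=gt_ig^{-1}\), and so \(w'=gwg^{-1}\). For the first block we have \(t_1=w'^qt'_1g=gw^qt_1\) for some \(q\). Hence \(g=w^{-q}\).
\end{proof}

These lemmas say nothing about tuples of small energy. Those will be handled by lifting to an earlier group.

\begin{definition}
Let \(\bar\Gamma\) act on a space. A homomorphism \(\Gamma\to\bar\Gamma\) is \defn{\(L\)-liftable} if, for each point, the set \(B\) of elements moving that point by at most \(L\) has a section \(s\colon B\to\Gamma\) such that \(s(gh)=s(g)s(h)\) whenever \(g,h,gh\in B\).

Let \(\K_L\) be the smallest class which contains the trivial group, and which contains every group with a \(1\)-tame action that receives an \(L\)-liftable homomorphism from a member of \(\K_L\).
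\end{definition}

Free groups belong to \(\K_L\), since they act on Cayley trees with edges longer than \(L\). Given bounds on energy and on word length, and \(L\) large enough, a tuple and its lift satisfy the same equations of that length. In the rest of this section, statements concern arbitrary \(A\)-tame actions of groups in \(\K_L\), for \(L\) large enough.

Call a pair of words \((a,b)\) in \(k\) variables \defn{dominant} if \(a\) lies in the commutator subgroup, \(b\) is a conjugate of \(a\), and for every non-cyclic \(k\)-tuple \(z\) the values \(a(z)\), \(b(z)\) do not commute and satisfy \(\en(z)\leq\|a(z)\|+O(A)\). Lemma~\ref{Energy}(3) gives a dominant pair in two variables.

\begin{lemma}\label{Hash}
Suppose that there is a dominant pair in \(k\) variables. Then the commutator subgroup contains words \(H_1,\dots,H_4\) such that, for non-cyclic \(k\)-tuples \(z\) and \(z'\):
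\begin{enumerate}
\item \(H_i(z)\neq1\) and \(\en(z)\leq\frac12\|H_i(z)\|+O(A)\);
\item if \(H_i(z)\) commutes with \(H_j(z')\), then \(i=j\) and \(z'\) is conjugate to \(z\) by a power of \(H_i(z)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Let \(H_i\) consist of \(k+1\) blocks in \((a(z),b(z))\), with
\[
(t_1,\dots,t_{k+1})=(z_1,\dots,z_k,(z_1\cdots z_k)^{-1}).
\]
Use disjoint sets of indices for different \(i\). If \(\alpha=\|a(z)\|\geq A\), this is a \(C\)-word for a constant \(C\) independent of \(n\). If \(\alpha<A\), then \(\en(z)=O(A)\). This proves the inequality in (1).

The remaining claims concern the group alone. We prove them by induction on the construction of \(\K_L\), using the given \(1\)-tame action. If \(\alpha\geq1\), then \(H_i(z)\) is loxodromic. Otherwise \(z\) has bounded energy, and \(H_i(z)\neq1\) follows by lifting.

Suppose that \(w=H_i(z)\) and \(w'=H_j(z')\) commute, with \(\alpha\geq\alpha'\). The word \(H_j\) has length \(O(n)\), so \(\|w'\|\leq C'n(\alpha'+1)\) with \(C'\geq1\) independent of \(n\). If \(\alpha\geq26C'\), then Lemma~\ref{Tiles} gives \(\alpha'\geq\alpha/(26C')\), and Lemma~\ref{Matching}(2) applies.

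Otherwise \(z\) and \(z'\) have bounded energy. By \eqref{displacement}, points which nearly realise these energies are boundedly close to \(\Lambda_w=\Lambda_{w'}\). After conjugating \(z'\) by a power of \(w\), the combined tuple \((z,z')\) therefore has bounded energy. Lift it, apply the induction hypothesis, and project back.
\end{proof}

\begin{lemma}\label{Five}
There is a dominant pair in five variables.
\end{lemma}
\begin{proof}
Take \(H_1,\dots,H_4\) for \(k=2\). For pairs \(z\), \(z'\), put \(z\wedge z'=(H_1(z),H_2(z'))\). This pair is non-cyclic exactly when both \(z\) and \(z'\) are. In that case its energy is at least each of theirs, up to \(O(A)\).

For a quadruple \(y\), combine its six pairs of entries by \(\wedge\), and let \((a,b)\) be the dominant pair of Lemma~\ref{Energy}(3) evaluated on the result. Put
\[
u=y_1y_2,\qquad u'=y_3y_4\,U_1(a,b),
\]
with a new large exponent \(n\). Suppose that no two entries of \(y\) commute. We claim that \(u\) and \(u'\) do not commute and that \(\en(y)\leq\|u'\|+O(A)\).

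By Lemma~\ref{Energy}(2), \(\en(y)\leq\alpha+O(A)\), where \(\alpha=\|a\|\). If \(\alpha\geq A\), then \(u'\) is a \(C\)-word with \(C\) independent of \(n\), whereas \(u\neq1\) and \(\|u\|=O(\alpha)\). Both claims then follow from Lemma~\ref{Tiles}. If \(\alpha<A\), the inequality is clear, and non-commutation follows by lifting as in Lemma~\ref{Hash}.

Define \(z\vee z'\) to be \((u,u')\) for \(y=(H_1(z),H_2(z'),H_3(z),H_4(z'))\). If both pairs are cyclic, then \(z\vee z'=(1,1)\). If exactly one is non-cyclic, then \(a=b=1\), so that \(z\vee z'\) is \((H_1(z),H_3(z))\) or \((H_2(z'),H_4(z'))\). If both are non-cyclic, the claim above applies. So \(z\vee z'\) is non-cyclic as soon as one argument is, and its energy is at least that of each non-cyclic argument, up to \(O(A)\).

Now combine the ten pairs of entries of a quintuple by \(\vee\), and apply parts (2) and (3) of Lemma~\ref{Energy}.
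\end{proof}

\begin{proposition}\label{Gate}
There is a pair \(G\) of words in five variables, both in the commutator subgroup, which is injective on non-cyclic quintuples. For such a quintuple, \(G(z)=(a,b)\) consists of non-commuting conjugate elements, and \(\en(z)\leq\frac12\|a\|+O(A)\).
\end{proposition}
\begin{proof}
Take \(G=(H_1,H_2H_1H_2^{-1})\), using Lemmas~\ref{Hash} and~\ref{Five}. If \(G(z)=G(z')=(a,b)\), then \(z'=a^qza^{-q}\) for some \(q\). Hence \(b=a^qba^{-q}\), so \(q=0\).
\end{proof}

We fix \(G\), and an \(L\) for which the proposition holds, once and for all.

\section{Coning off and small cancellation}\label{section operations}

In a \(1\)-tame action on \(X\), call a centraliser \defn{short} if it has a loxodromic generator \(g\) with \(\|g\|\leq1\). Let \(Z\) be the graph with vertex set \(X\) in which two points are adjacent if they are at distance at most \(1\), or lie on the axis of the same short centraliser. By~\cite[Proposition~2.6]{KR}, \(Z\) is \(O(1)\)-hyperbolic, and geodesics of \(X\) and of \(Z\) with the same ends are \(O(1)\)-Hausdorff close in \(Z\). By (H1), it follows that the projections of a point on a quasi-convex subset of \(X\), taken in \(X\) and in \(Z\), are \(O(1)\)-close in \(Z\).

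\begin{lemma}\label{Cone}
The action on \(Z\) is \(O(1)\)-tame, and \(\|g\|_Z\leq\|g\|_X\). The elliptic elements in \(Z\) are those elliptic in \(X\) and those in short centralisers. All others satisfy \(\|g\|_Z\geq\varepsilon_1\), for an absolute constant \(\varepsilon_1>0\).
\end{lemma}
\begin{proof}
Let \(g\) generate a loxodromic centraliser which is not short. By (T2), the ends of an edge of \(Z\) have \(X\)-projections on \(\Lambda_g\) at distance \(O(\|g\|_X)\). Thus a path in \(Z\) from \(p\) to \(g^kp\) has length at least \(\varepsilon_1k-O(1)\). This proves the claims on translation lengths. The axis of \(g\) in \(Z\) is \(O(1)\)-close to its axis in \(X\). For the other centralisers we keep the sets \(\Lambda_E\), which have bounded diameter in \(Z\).

An \(X\)-geodesic \([p,gp]\) passes within \(O(1)\) of \(\Lambda_g\), and hence so does a \(Z\)-geodesic. This gives (T1). For (T2), suppose that \(\|g\|_X\geq\|h\|_X\). The \(X\)-projection of \(\Lambda_h\) on \(\Lambda_g\) is \(O(1)\)-close to part of a geodesic \([p,g^{12}p]\) with \(p\in\Lambda_g\). Its diameter in \(Z\) is therefore at most \(12\|g\|_Z+O(1)\).
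\end{proof}

Next let \(\Gamma\) act on a \(\delta\)-hyperbolic space \(X\). Let \(\Rel\) be a conjugation-invariant set of loxodromic elements, each generating the stabiliser of its axis. Put \(N=\langle\Rel\rangle\) and \(\bar\Gamma=\Gamma/N\). Attach a hyperbolic cone of radius \(\rho\) to \(X\) along each of these axes, to obtain \(\dot X\), and put \(\bar X=\dot X/N\). Distinct apices are at least \(2\rho\) apart. For points of \(X\) we have \(d_{\dot X}\leq d_X\), and also
\begin{equation}\label{sinh}
d_X\leq\pi\sinh(d_{\dot X}/2)\qquad\text{whenever }d_{\dot X}<2\rho;
\end{equation}
see~\cite[Sections~4 and~5]{Coulon14}. We use the small cancellation theorem in the following form, in which the action need not be proper.

\begin{theorem}[{\cite{DG}, \cite[Section~5]{Coulon16}; see~\cite[Theorem~4.12]{CSW}}]\label{SC}
There are absolute constants \(\delta_0,\delta_1,\Delta_0,\rho_0>0\) with the following property. Let \(\rho\geq\rho_0\) and \(\delta\leq\delta_0\). Suppose that the \(5\delta\)-neighbourhoods of the axes of distinct elements of \(\Rel\) meet in diameter at most \(\Delta_0\), and that \(\|r\|>100\pi\sinh\rho\) for all \(r\in\Rel\). Then:
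\begin{enumerate}
\item \(\dot X\) and \(\bar X\) are \(\delta_1\)-hyperbolic;
\item if \(c\) is the apex of \(r\), then its image \(\bar c\) has trivial stabiliser in \(\bar\Gamma\), and \(B(c,\rho/2)/\langle r\rangle\to B(\bar c,\rho/2)\) is an isometry;
\item if \(p\) is at least \(\rho/10\) from every apex, then \(B(p,\rho/20)\to B(\bar p,\rho/20)\) is an isometry, and each non-trivial element of \(N\) moves \(p\) by at least \(\rho/5\).\noproof
\end{enumerate}
\end{theorem}

\begin{lemma}\label{Quotient}
For each \(\varepsilon>0\) there are \(A\geq1\) and \(\varepsilon'>0\) with the following property. Let \(t>0\), and let \(\rho\) be large in terms of \(\varepsilon\) and \(t\). In the situation of Theorem~\ref{SC}, suppose that the action on \(X\) is \(1\)-tame and that loxodromic elements have \(\|g\|\geq\varepsilon\). Then:
\begin{enumerate}
\item \(\bar\Gamma\) is sparse, its action on \(\bar X\) is \(A\)-tame, and its loxodromic elements have \(\|\bar g\|\geq\varepsilon'\);
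\item \(\Gamma\to\bar\Gamma\) is \(t\)-liftable, in such a way that elliptic elements have elliptic lifts;
\item non-cyclic tuples of energy at most \(1\) in \(X\) have non-cyclic images, and two of them are conjugate if their images are;
\item if \(B\) is an aspherical complex with fundamental group \(\Gamma\), then attaching one \(2\)-cell for each conjugacy class in \(\Rel\) gives an aspherical complex.
\end{enumerate}
\end{lemma}
\begin{proof}
Throughout, \(\rho\) is large compared with all other constants, none of which depends on it.

\emph{Lifting.} Suppose that a non-trivial element moves \(\bar p\) by at most \(t\). It fixes no apex, so \(\bar p\) is more than \(\rho-t\) from every apex. Hence \(\bar p\) is within \(t\) of the image of some \(p\in X\). By Theorem~\ref{SC}(3), each element moving \(\bar p\) by at most \(t\) has a unique lift moving \(p\) by at most \(3t\) in \(\dot X\), and these lifts are multiplicative. By \eqref{sinh} they move \(p\) by at most \(\pi\sinh(3t/2)\) in \(X\). In particular, by (H3), subgroups of \(\bar\Gamma\) with bounded orbits embed in \(\Gamma\). So \(\bar\Gamma\) is torsion-free.

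\emph{Loxodromic elements.} Let \(L_0\leq\|g\|_X\leq\rho/1000\), where \(L_0\) is a large absolute constant. Let \(\ell\) be the infimum of the displacement of \(g\) on \(\dot X\). As \(g\) stabilises no cone, a point \(p\) moved by at most \(\ell+1\) lies within \((\ell+1)/2\) of \(X\). Then \eqref{sinh} gives \(L_0\leq\pi\sinh(\ell+1)\), so \(\ell\) is large. By (H3) and (H4), the Gromov product of \(g^{-1}p\) and \(gp\) at \(p\) is \(O(1)\). These three points map isometrically to \(\bar X\), so \(\|\bar g\|\geq1\) by (H2). Taking powers, we find
\[
\|\bar g\|\geq\min\bigl(1,\|g\|_X/(2L_0)\bigr)\qquad\text{whenever }\|g\|_X\leq\rho/1000.
\]
This proves (2). An element with \(\|\bar g\|\leq1\) moves some point by \(O(1)\) and can be lifted. It is therefore elliptic, or satisfies \(\|\bar g\|\geq\varepsilon'=\min(1,\varepsilon/(2L_0))\).

\emph{Acylindricity.} Fix an absolute constant \(t_0\), large in terms of \(\delta_1\). We claim that there is an absolute \(D\) such that:
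\begin{itemize}
\item[(\(*\))] the elements which move two points at distance at least \(D\) by at most \(t_0\) lie in a trivial or loxodromic cyclic subgroup.
\end{itemize}
By (H3) we may bring the distance down to \(D\), at the cost of replacing \(t_0\) by \(t_0+O(1)\). Lift the configuration inside one ball of Theorem~\ref{SC}(3). We obtain two points of \(X\), at distance at least \(D-O(1)\), which all the lifts move by \(O(1)\) in \(X\). For large \(D\), by \eqref{displacement} and (T2), the non-trivial lifts are loxodromic and lie in one centraliser. Its generator has bounded translation length, so has loxodromic image. This proves (\(*\)).

By (\(*\)) and the bound \(\varepsilon'\), the number of such elements is uniformly bounded. Hence the action on \(\bar X\) is acylindrical~\cite[Proposition~5.31]{DGO}.

\emph{Tameness.} Consider the commensurator of \(\langle\bar g\rangle\), where \(\bar g\neq1\). If \(\bar g\) is loxodromic, this is virtually cyclic~\cite[Lemma~6.5 and Corollary~6.6]{DGO}, and so infinite cyclic. If \(\bar g\) is elliptic, choose \(o\) whose \(\langle\bar g\rangle\)-orbit has diameter \(O(1)\). For \(h\) in the commensurator, a non-trivial power of \(\bar g\) moves both \(o\) and \(ho\) by \(O(1)\). So \(d(o,ho)<D\) by (\(*\)). The commensurator then embeds in \(\Gamma\), inside the commensurator of a cyclic subgroup, and is again infinite cyclic. It follows that \(\bar\Gamma\) is sparse.

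For an elliptic centraliser \(E\), let \(\Lambda_E\) be an orbit of diameter \(O(1)\). By (H3) and (\(*\)), the midpoint of \([p,\bar gp]\) is within \(D\) of it for every \(\bar g\in E\setminus\{1\}\). This gives (T1). For loxodromic elements, (T1) follows from (H4) and the bound \(\varepsilon'\).

Suppose that the axes of \(g\) and \(h\) overlap by more than \(12\max(\|g\|,\|h\|)+D+O(1)\). The words \([g,h]\) and \(g[g,h]g^{-1}\) have at most six letters and exponent sums zero. So they move a central segment of length \(D\) by \(O(1)\), and commute by (\(*\)). Hence \(g\) and \(h\) commute. This gives (T2), and proves (1).

\emph{Conjugacy.} The images in (3) are non-cyclic by Theorem~\ref{SC}(3). Suppose that \(x\) and \(x'\) have the same image, and move points \(o\) and \(o'\) of \(X\), respectively, by at most \(2\). By Lemma~\ref{Energy}(1), the images of these points are \(O(A)\) apart. After conjugating \(x'\) by an element of \(N\), we have \(d_{\dot X}(o,o')=O(A)\). Then \(x_i^{-1}x'_i\in N\) moves \(o\) by \(O(A)\), and is trivial.

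\emph{Asphericity.} Take Rips complexes with parameter a large multiple of \(\delta_1\). Those of \(\dot X\), of \(\bar X\) and of balls in them are contractible. Let \(\mathsf U\) be the complex on the points more than \(\rho/4\) from every apex. Let \(\mathsf B_c\) be the complex on the ball of radius \(\rho/3\) about the apex \(c\). These cover the complex of \(\dot X\), and the \(\mathsf B_c\) are disjoint.

By Theorem~\ref{SC}, \(N\) acts freely on \(\mathsf U\). The quotients \(\mathsf U/N\) and \((\mathsf U\cap\mathsf B_c)/\langle r\rangle\) are the corresponding complexes in \(\bar X\). Taking homotopy orbits, we find that \(BN\) is the homotopy pushout of
\[
\mathsf U/N\longleftarrow\coprod(\mathsf U\cap\mathsf B_c)/\langle r\rangle\longrightarrow\coprod B\langle r\rangle,
\]
with one summand for each \(N\)-orbit of apices. Replacing each circle \(B\langle r\rangle\) by a disc gives the Rips complex of \(\bar X\) up to homotopy. So \(BN\), with one disc attached for each \(N\)-conjugacy class in \(\Rel\), is contractible. This is the universal cover of the complex in (4).
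\end{proof}

\section{Aspherical laws}\label{section laws}

\begin{definition}
A \defn{boundary condition} in variables \(x_1,\dots,x_k\) consists of finitely many \defn{faces} \(\varphi\), each with a word \(c_\varphi\) in the commutator subgroup. A face is a system of equations of the forms \(x_\alpha=x_\beta\) and \(x_\alpha=1\). We write \(\partial(\Gamma)\subseteq\Gamma^k\) for the set of tuples which satisfy some face.

The condition is \defn{coherent} over a variety if, in each of its groups, \(c_\varphi(x)=c_\psi(x)\) whenever \(x\) satisfies both \(\varphi\) and \(\psi\). A word \(f\) \defn{imposes} the laws \(f(x)=c_\varphi(x)\), for \(x\) satisfying \(\varphi\).
\end{definition}

Given a boundary condition and a label \(j\geq1\), we build a word out of \(G\) in two rounds. First put \(q_0=(1,1)\) and
\[
q_\nu=G(q_{\nu-1},x_\alpha,x_\beta,1),
\]
running once through the pairs of variables. Let \(q\) be the last pair obtained.

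Next form a list \(w_1,\dots,w_l\). It starts with \(x_1,\dots,x_k\), and continues with the entries of all \(q_\nu\) and all initial subwords of all \(c_\varphi\). It ends with one or more copies of \(1\), so many that \(l\) is an odd multiple of \(2^j\). Put \(s_0=(1,1)\) and
\[
s_\nu=G(s_{\nu-1},q,w_\nu),\qquad(a,b)=s_l,\qquad f=U_1(a,b)\cdots U_J(a,b).
\]
Here \(J\) and the exponent \(n\) are absolute constants, chosen in the proof of Theorem~\ref{Aspherical}. Since \(w_l=1\), the word \(f\) lies in the second derived subgroup. We call the \(w_\nu\) and the entries of the \(s_\nu\) the \defn{wires}.

\begin{lemma}\label{Wires}
Let \(x\) be a non-cyclic tuple in a group of \(\K_L\) with an \(A\)-tame action. Then \(a(x)\) and \(b(x)\) are conjugate and do not commute, and together they determine \(j\) and \(x\). The tuple of all wires has energy \(O(\|a(x)\|+A)\), with a constant independent of the boundary condition and of \(j\).
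\end{lemma}
\begin{proof}
By Proposition~\ref{Gate}, \(q\) is non-cyclic, and hence so is \(s_\nu\) for \(\nu\geq1\). We may thus invert \(G\) repeatedly, starting from \(s_l\) and stopping on reaching \((1,1)\). This recovers \(l\) and the list, and so \(j\) and \(x\).

Put \(e_\nu=\en(s_{\nu-1},q,w_\nu)\). Then \(e_l\leq\frac12\|a\|+O(A)\) and \(e_\nu\leq\frac12e_{\nu+1}+O(A)\). Hence \(e_\nu\leq\|a\|+O(A)\) for all \(\nu\). All these quintuples contain \(q\). By Lemma~\ref{Energy}(1), points which nearly realise their energies are within \(O(\|a\|+A)\) of one another.
\end{proof}

\begin{theorem}\label{Aspherical}
There are \(J\) and \(n\) with the following property. Take boundary conditions labelled \(1,\dots,m\), with associated words \(f_j\). Let \(\V_j\) be the variety defined by the laws which \(f_1,\dots,f_j\) impose, with \(\V_0=\Grp\). Suppose that the \(j\)th condition is coherent over \(\V_{j-1}\). Let \(P\) be free of finite rank, and \(\Gamma\) its reflection in \(\V_m\). Then:
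\begin{enumerate}
\item \(\Gamma\) is torsion-free, and its non-trivial elements have locally cyclic centralisers;
\item \(\Gamma\) has an aspherical presentation on the basis of \(P\), with one relator for each \(j\) and each conjugacy class of non-cyclic tuples in \(\partial_j(\Gamma)\). This relator is \(c_\varphi(\tilde x)^{-1}f_j(\tilde x)\), where \(\tilde x\) is a lift to \(P\) of a tuple in the class and satisfies a face \(\varphi\).
\end{enumerate}
\end{theorem}
\begin{proof}
A \emph{boundary tuple} is a label \(j\) together with a non-cyclic tuple \(x\) in \(\partial_j\). Call it elliptic if \(a(x)\) is. We construct successive quotients \(\Gamma_i\in\K_L\) of \(\Gamma_0=P\), with \(1\)-tame actions on spaces \(X_i\), such that:
\begin{itemize}
\item[(a)] loxodromic elements have \(\|g\|\geq\varepsilon\), for an absolute \(\varepsilon>0\), and translation lengths are at least halved at each step;
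\item[(b)] \(\Gamma_i\) has an aspherical presentation, extending that of \(\Gamma_{i-1}\), with relators of the stated form. The tuples \(\tilde x\) used represent each conjugacy class of elliptic boundary tuples of \(\Gamma_i\) exactly once.
\end{itemize}
For \(X_0\) take a Cayley tree.

Given \(X=X_i\), form the graph \(Z\) of Lemma~\ref{Cone}. Call a boundary tuple \emph{new} if \(a(x)\) lies in a short centraliser. For each conjugacy class of new tuples choose a face \(\varphi\) which it satisfies, and put \(r(x)=c_\varphi(x)^{-1}f_j(x)\). Let \(\Rel\) be the set of these elements. By Lemma~\ref{Wires}, they are \(C\)-words in \(X\) with \(C=O(1/\varepsilon)\).

The centralisers of their tiles are short, and distinct short axes have overlap \(O(1)\) by (T2). We take \(n\) so large that every tile is much longer than this. Then:
\begin{itemize}
\item[(\(\dagger\))] the \(X\)-projection of a short axis on the axis of some \(r\in\Rel\) never contains two whole tiles.
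\end{itemize}
Hence an edge of \(Z\) advances along the axis of \(r\) by at most two tiles. A period has at least \(3J\) tiles, so \(\|r\|_Z\geq J\).

\emph{We claim that there is an absolute \(\Delta\) with the following property: if the axes of \(r=r(x)\) and \(r'=r(x')\) overlap in \(Z\) by more than \(\Delta\), then the labels agree and \(x'\) is conjugate to \(x\) by a power of \(r\).}

Since \(a(x)\) is elliptic in \(Z\), its wires have energy \(O(1)\) there, by Lemma~\ref{Wires}. By \eqref{displacement}, the short axes of consecutive tiles are \(O(1)\) apart in \(Z\). So any twenty consecutive tiles have diameter \(O(1)\) in \(Z\). Recall that projections in \(X\) and \(Z\) agree up to \(O(1)\). Thus, for a suitable absolute \(\Delta\), the two axes run parallel in \(X\) along twenty tiles of each word.

By (\(\dagger\)), the middle half of a tile of one word contains no two whole tiles of the other. Hence \(\alpha/\alpha'\) and its inverse are bounded in terms of \(J\). For large \(n\), Lemma~\ref{Matching}(1) gives prefixes \(Q\), \(Q'\) of blocks of the same index such that \(g=Q'^{-1}Q\) conjugates \((a,b)\) to \((a',b')\). By Lemma~\ref{Wires} the labels agree and \(x'=gxg^{-1}\). Consequently \(r'=grg^{-1}\). Writing \(Q=r^qQ_0\) and \(Q'=gr^{q'}Q_0g^{-1}\), we find \(g=r^{q-q'}\). This proves the claim.

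It follows that distinct elements of \(\Rel\) have overlap at most \(\Delta\), and that conjugacy classes in \(\Rel\) correspond bijectively to those of new tuples. If \(u\) stabilises the axis of \(r(x)\), the claim applied to \(x'=uxu^{-1}\) shows that \(u\in\langle r(x)\rangle\).

We now choose the constants, in the following order.
\begin{itemize}
\item Take an absolute \(\sigma\leq\frac12\) so small that the rescaled space \(\sigma Z\) satisfies the bounds \(\delta_0\) and \(\Delta_0\) of Theorem~\ref{SC}, that the action on it is \(1\)-tame, and that its elliptic boundary tuples have energy at most \(1\).
\item Let \(A\) and \(\varepsilon'\) be given by Lemma~\ref{Quotient} for the lower bound \(\sigma\varepsilon_1\). Put \(\varepsilon=\min(1,\varepsilon'/A)\).
\item Take \(t\geq LA\) larger than the product of two quantities: the bound \(O(A)\) which Lemma~\ref{Wires} gives for elliptic tuples, and the total length of \(G\). Take \(\rho\) as required by Lemma~\ref{Quotient}.
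\item Take \(J\) with \(\sigma J>100\pi\sinh\rho\). Finally take \(n\) large in terms of \(\varepsilon\) and \(J\).
\end{itemize}
None of these choices depends on \(i\), on the rank, or on the boundary conditions.

Apply Lemma~\ref{Quotient} to \(\sigma Z\). Put \(\Gamma_{i+1}=\bar\Gamma\), and let \(X_{i+1}\) be the resulting space \(\bar X\) scaled by \(1/A\). Then \(\Gamma_{i+1}\in\K_L\), condition (a) holds, and the enlarged presentation is aspherical.

The old and new tuples together represent the conjugacy classes of boundary tuples which are elliptic in \(Z\). By Lemma~\ref{Quotient}(3), their images are non-cyclic and pairwise non-conjugate. Conversely, let \(\bar x\) be an elliptic boundary tuple of \(\Gamma_{i+1}\). By Lemma~\ref{Wires}, all its wires move one point of \(\bar X\) by \(O(A)\), so they lift simultaneously. Each wire arises from others by applying \(G\) or by multiplying by a letter. The lifts are therefore the wires of a tuple \(x\), which satisfies the same faces as \(\bar x\). Moreover \(a(x)\) is elliptic in \(Z\) by Lemma~\ref{Quotient}(2). This proves (b).

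Let \(\Gamma_\infty\) be the direct limit. It satisfies (1), and the union of the presentations is aspherical. The chosen tuples are non-cyclic and pairwise non-conjugate in \(\Gamma_\infty\), since they are so at every stage. Each boundary tuple of \(\Gamma_\infty\) lifts to one of \(P\), which by (a) eventually becomes elliptic. So the chosen tuples represent all conjugacy classes.

It remains to show that \(\Gamma_\infty=\Gamma\). All relators are instances of the laws. Conversely, suppose that \(\Gamma_\infty\in\V_{j-1}\), and let \(x\) satisfy a face \(\varphi\) of the \(j\)th condition. If \(x\) is cyclic, then \(f_j(x)=1=c_\varphi(x)\). Otherwise a relator gives \(f_j(x)=c_\psi(x)\) for some face \(\psi\) satisfied by \(x\), and this equals \(c_\varphi(x)\) by coherence. By induction, \(\Gamma_\infty\in\V_m\).
\end{proof}

\section{Induction in homotopy}\label{section induction}

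We begin with the obstruction.

\begin{proposition}\label{Necessary}
If a variety of groups represents \(R\) and \(\pi_0R=\Z\), then the homotopy groups of \(R\) are countable and \(\pi_1R=0\).
\end{proposition}
\begin{proof}
We have \(\pi_iR=\pi_{i+1}\Gamma(S^1)\), which is countable. Taking \(i=0\) shows that the variety contains \(\Z\). Let \(\Gamma_2\) be its free group of rank two. The Moore \(2\)-cycles of \(\Gamma(S^1)\) form the subgroup \(\gamma_2\Gamma_2\). Since \(\Gamma(S^1)\) is connected, conjugation acts trivially on \(\pi_2\). So \(\pi_1R\) is a quotient of \(\gamma_2\Gamma_2/\gamma_3\Gamma_2\).

Suppose that this last group is non-zero. A variety of nilpotency class at most two which contains \(\Z\) is determined by the exponent of the commutator. So for some prime \(p\) our variety contains the variety \(\mathcal N\) defined by \([[x,y],z]=[x,y]^p=1\). Let \(x\), \(y\) be the generators of \(\Gamma(S^1\vee S^1)\) in degree one. The cycle
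\[
[s_0x,s_1y]\,[s_1x,s_0y]^{-1}
\]
is killed by both projections to \(\Gamma(S^1)\). As the variety represents \(R\), it is therefore a boundary.

For \(\mathcal N\), however, the kernel of the pair of projections is \(\mathbb F_p[S^1\wedge S^1]\). Its homotopy groups inject, because the pair of projections has a section as a map of simplicial sets. Our cycle maps to the shuffle product of the two fundamental classes, which generates \(\pi_2\) of this kernel. This is a contradiction.
\end{proof}

From now on, \(R\) is connective with countable homotopy groups, \(\pi_0R=\Z\) and \(\pi_1R=0\). Put \(T(S)=\Omega^\infty(R\wedge S)\). We construct varieties \(\V_j\) as in Theorem~\ref{Aspherical}, with reflectors \(F_j\). They all contain the abelian groups.

Let \(\BB_j\) be the \(\infty\)-category of \emph{unpointed} spaces \(B\Gamma\), where \(\Gamma\in\V_j\) is countable and has property (1) of Theorem~\ref{Aspherical}. Its mapping spaces are the groupoids of homomorphisms and conjugations. Along with \(\V_j\) we construct a functor \(\Phi_j\) from \(\BB_j\) to \(R\)-modules, and a natural map \(\tR\to\Phi_j\), such that
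\begin{equation}\label{structure}
\tR(BP)\longrightarrow\Phi_j(BF_jP)\quad\text{is an equivalence}
\end{equation}
for every free group \(P\) of finite rank. We start with \(\V_0=\Grp\) and \(\Phi_0=\tR\). Note that \eqref{structure} gives \(\Phi_j(*)=0\) and \(\Phi_j(S^1)\simeq\Sigma R\). It also gives a natural map
\[
\tau\colon F_jP(S)=\Omega BF_jP(S)\longrightarrow\Omega^{\infty+1}\Phi_j(BF_jP(S))\simeq T(S),
\]
which induces abelianisation on \(\pi_0\).

Let \(K\) be a finite wedge of copies of \(\Delta^1/\partial\Delta^1\). For a non-empty proper face \(\sigma\) of \(\Delta^m\), write \(K_\sigma\) for the corresponding set of simplices. Let \(M=\lim_\sigma T(K_\sigma)\) be the matching space.

A \defn{lifting problem} over \(\V_j\) consists of a map \(t\colon\partial\Delta^m\to F_jP(K)\), a point \(y\in T(K_m)\), and a path in \(M\) from \(\partial y\) to \(\tau(t)\). A \defn{solution} is an \(m\)-simplex \(h\) with boundary \(t\), together with a path from \(\tau(h)\) to \(y\) whose boundary is homotopic to the reverse of the given path. Problems with \(m\leq1\) always have solutions.

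\subsection*{A key lemma}

\begin{lemma}[Key Lemma]\label{Key}
Suppose that \(\V_j\) and \(\Phi_j\) have been constructed by repeated use of this lemma. Given a lifting problem over \(\V_j\) with \(m\geq2\), there are a boundary condition, coherent over \(\V_j\), and a map \(\Phi_j\to\Phi_{j+1}\) of functors on \(\BB_{j+1}\), such that \eqref{structure} holds for \(j+1\) and the problem has a solution over \(\V_{j+1}\).
\end{lemma}
\begin{proof}
\emph{The new laws.} Lift the faces of \(t\) to words \(t_0,\dots,t_m\in P(K_{m-1})\). Choose \(g\in P(K_m)\) whose abelianisation is the component of \(y\), taking \(g=1\) if that component is zero. Then \(t_id_i(g)^{-1}\) lies in the commutator subgroup.

View homomorphisms \(x\colon P(K_m)\to\Gamma\) as tuples. The \(i\)th face of our boundary condition says that \(x\) factors through \(d_i\). Its word is the image of \(t_id_i(g)^{-1}\) under a section of \(d_i\). The condition is coherent over \(\V_j\) because \(t\) is a simplicial map. Put \(h=f_{j+1}g\). The new laws say that \(d_ih=t_i\), and the new relators are conjugate to values of the words \(t_i^{-1}d_ih\).

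The points \(\tau(h)\) and \(y\) lie in the same component. Choose a path between them. Together with the given path, it yields a path \(\gamma\) in \(M\) from \(\tau(\partial h)\) to \(\tau(t)\). Over \(\V_{j+1}\) we have \(\partial h=t\), and the problem is solved if \(\gamma\) then becomes a null-homotopic loop.

\emph{The index functor.} On \(\BB_{j+1}\), consider
\[
D(B\Gamma)=\hocolim_\sigma\Map(BP(K_\sigma),B\Gamma).
\]
Let \(D_0\subseteq D\) be the union of the components of cyclic tuples, and put \(I=D/D_0\).

A tuple \(x\) is a sequence \(x_1,\dots,x_m\) in a power of \(\Gamma\), with one factor for each circle of \(K\). Put \(x_0=x_{m+1}=1\). Then \(x\) factors through \(\sigma\) exactly when \(\sigma\) contains every \(i\) with \(x_i\neq x_{i+1}\). For non-trivial \(x\in\partial_{j+1}(\Gamma)\), these faces form a poset with a least element, which is contractible. A non-cyclic tuple has trivial centraliser. Hence \(I(B\Gamma)\) is the discrete set of conjugacy classes of non-cyclic tuples in \(\partial_{j+1}(\Gamma)\), with a base point added.

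A non-trivial cyclic tuple is a surjection \(\lambda\colon P(K_m)\to\Z\), unique up to sign, followed by an injection. It factors through the same faces as \(\lambda\). The trivial tuple contributes the subfunctor \(\partial\Delta^m\times\Map(*,-)\). The quotient of \(D_0\) by this subfunctor is therefore a wedge of copies of \(\Map(S^1,-)/\Map(*,-)\), one for each \(\pm\lambda\in\partial_{j+1}(\Z)\). By the Yoneda lemma and \(\Phi_j(*)=0\), the spectra of natural transformations on \(\BB_{j+1}\) are
\begin{align*}
\Nat(\Sigma^\infty_+D,\Phi_j)&\simeq\lim_\sigma\Phi_j(BF_{j+1}P(K_\sigma)),\\
\Nat(\Sigma^\infty_+D_0,\Phi_j)&\simeq\prod_{\pm\lambda}\Phi_j(S^1)\simeq\prod_{\pm\lambda}\Sigma R.
\end{align*}

\emph{The new functor.} The quotient maps induce a map
\[
M\simeq\Omega^{\infty+1}\lim_\sigma\Phi_j(BF_jP(K_\sigma))\longrightarrow\Omega^{\infty+1}\Nat(\Sigma^\infty_+D,\Phi_j).
\]
Since \(\partial h=t\) over \(\V_{j+1}\), it turns \(\gamma\) into a loop, with class \(\theta\in\pi_2\Nat(\Sigma^\infty_+D,\Phi_j)\). The restriction of \(\theta\) to \(D_0\) lies in \(\prod\pi_1R=0\). So \(\theta\) factors through a natural map of \(R\)-modules
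\[
\Sigma^2R\wedge I\longrightarrow\Phi_j.
\]
Let \(\Phi_{j+1}\) be its cofibre. The class \(\theta\) vanishes in \(\Phi_{j+1}\). Once \eqref{structure} is known for \(j+1\), this says precisely that \(\gamma\) becomes null-homotopic in \(M\).

\emph{The equivalence \eqref{structure}.} Let \(\Gamma=F_{j+1}P\). For \(e\leq j+1\), let \(C_e\) be the cofibre of \(\tR(BP)\to\Phi_e(B\Gamma)\). We show by induction that \(C_e\) is a sum of copies of \(\Sigma^2R\), indexed by the relators of Theorem~\ref{Aspherical} whose label exceeds \(e\). For \(e=0\), this is the asphericity of the presentation.

The module \(C_e\) is the cofibre of a map to \(C_{e-1}\) from a sum of copies of \(\Sigma^2R\). This sum has one summand for each conjugacy class of non-cyclic tuples in \(\partial_e(\Gamma)\), and so one for each relator with label \(e\). It suffices to see that each summand maps to the class of its own relator, up to sign.

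Use the notation above for the \(e\)th lifting problem. The lift \(\tilde x\) defining the relator factors as \(d_i\) followed by a homomorphism \(P'\to P\), where \(P'=P(K_{m-1})\). By naturality, we need only compute the \(i\)th component of \(\theta\) in the cofibre of
\[
\tR(BP')\longrightarrow\Phi_{e-1}(BF_eP').
\]
That component is a loop made of two paths from \(d_ih\) to \(t_i\). The first is the \(i\)th component of \(\gamma\), which comes from \(\tR(BP')\) by \eqref{structure} for \(e-1\). The second is the homotopy between these two loops in \(BF_eP'\). So in the cofibre, \(\theta\) is represented by that homotopy, which is the class of the relator \(t_i^{-1}d_ih\). This completes the induction, and shows that \(C_{j+1}=0\).
\end{proof}

\subsection*{The main result}

\begin{theorem}\label{Main}
Let \(R\) be a connective ring spectrum with \(\pi_0R=\Z\). Then \(R\) is represented by a variety of groups if and only if its homotopy groups are countable and \(\pi_1R=0\). In that case the variety \(\V\) can be chosen so that, in addition:
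\begin{enumerate}
\item the \(\infty\)-category of connected simplicial \(\V\)-groups is equivalent to that of \(R\)-modules with \(\pi_i=0\) for \(i\leq0\), by a functor which preserves the underlying spaces;
\item every finite group in \(\V\) is abelian.
\end{enumerate}
\end{theorem}
\begin{proof}
Necessity is Proposition~\ref{Necessary}. For sufficiency, note that over each \(\V_j\) there are only countably many lifting problems up to homotopy. Apply Lemma~\ref{Key} repeatedly, in such an order that every problem with \(m\geq2\) arising at any stage is eventually treated, whether or not it already has a solution.

Let \(\V=\bigcap_j\V_j\). Then \(\Gamma(S)\) is the direct limit of the groups \(F_jP(S)\), and the compatible maps \(\tau\) give \(\tau\colon\Gamma(S)\to T(S)\). A lifting problem over \(\V\) comes from a finite stage, and so has a solution. Thus, for a finite wedge of circles \(K\), the map of simplicial spaces \(\Gamma(K_\bullet)\to T(K_\bullet)\) is a trivial Kan fibration. It is therefore an equivalence on realisations~\cite[Section~A.5.3]{SAG}.

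Both prolonged functors preserve weak equivalences~\cite[Section~4]{BF}, filtered colimits and realisations. Every connected \(K\) is equivalent to the realisation of \([n]\mapsto BG_n\), where \(G\) is its Kan loop group. Each \(BG_n\) is equivalent to a wedge of circles. Hence \(\V\) represents \(R\).

(1) Consider the functor \(FP\mapsto\operatorname{colim}_j\Sigma^{-1}\Phi_j(BF_jP)\) on free \(\V\)-groups of finite rank. By \eqref{structure}, it preserves finite coproducts and sends \(\Z\) to \(R\). It therefore extends to a colimit-preserving functor \(\mathbf L\) from simplicial \(\V\)-groups to connective \(R\)-modules~\cite[Sections~5.5.8 and~5.5.9]{HTT}. Its right adjoint \(\mathbf U\) has underlying space \(\Omega^\infty\), so is conservative and preserves realisations.

We have \(\mathbf L\Gamma(K)\simeq R\wedge K\), and the unit at \(\Gamma(K)\) is \(\tau\). The bar resolution over pointed spaces presents any connected simplicial \(\V\)-group as a realisation of objects \(\Gamma(K)\) with \(K\) connected. So the unit is an equivalence on all connected objects. Since \(\mathbf U\) is conservative, the same then holds for the counit.

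(2) We have \(\pi_2\Gamma(S^1)=\pi_1R=0\). So there is a \(3\)-simplex with faces \(([x_1,x_2],1,1,1)\), and its abelianisation is zero. This gives a lifting problem at some finite stage, which is treated with \(g=1\). The resulting law expresses \([x_1,x_2]\) as a word in the second derived subgroup. Hence soluble groups in \(\V\) are abelian. A minimal non-abelian finite group is soluble, and (2) follows.
\end{proof}

\begin{corollary}\label{Homology}
Let \(F\) be the reflector onto the variety constructed in Theorem~\ref{Main}. For \(n\geq1\) there is a natural map
\[
H_n(Y,F)\longrightarrow\tR_n(BY),
\]
which is an isomorphism whenever \(F(Y)\) is trivial. This is the case for every group normally generated by finite perfect subgroups. For such a group, the \(n\)th \v Cech derived functor of \(F\) and the \(n\)-fold Hopf formula both give \(\tR_{n+1}(BY)\).
\end{corollary}
\begin{proof}
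By \eqref{structure}, \(\mathbf LF(P)\simeq\Sigma^{-1}\tR(BP)\) naturally in free groups \(P\). So \(\mathbf LF(P_\bullet)\simeq\Sigma^{-1}\tR(BY)\) for the comonadic resolution of \(Y\). The unit of the adjunction induces the required map. It is an equivalence when \(\pi_0F(P_\bullet)=F(Y)\) is trivial. By Theorem~\ref{Main}(2), a finite perfect group has no non-trivial quotient in \(\V\). The last claim follows from the main theorems of~\cite{AVdL} and~\cite{EGVdL}.
\end{proof}

\begin{example}
The spectra \(ku\), \(MU\) and \(MSO\) are represented by varieties of groups. So is the fibre product of \(\mathbb S[\frac12]\) and \(H\Z\) over \(H\Z[\frac12]\). The Hopf formulae of the corresponding variety compute the odd-primary stable homotopy groups of \(BY\) for all finite perfect \(Y\). The spectra \(\mathbb S\), \(ko\) and \(MSpin\) have \(\pi_1=\Z/2\), so no variety of groups represents them.
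\end{example}

\begin{remark}
Corollary~\ref{Homology} needs some hypothesis on \(Y\). Indeed \(H_n(\Z,F)=0\) for \(n\geq2\), whereas \(\tR_n(S^1)=\pi_{n-1}R\). Our varieties are defined by infinitely many laws. We leave open which ring spectra are represented by finitely based varieties, and what happens when \(\pi_0R\) is finite cyclic.
\end{remark}

\end{document}
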